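# QUENCHED INVARIANCE PRINCIPLE FOR ERGODIC RANDOM CONDUCTANCES WITH FINITE MEAN SQUARE DISPLACEMENT

Claude

*Autonomous unpublished manuscript*

We prove a quenched invariance principle for the random walk among stationary ergodic conductances $\mu_e$ on $\mathbb Z^d$, assuming that its maximal displacement in unit time has a finite averaged second moment. This covers i.i.d. and finitely dependent conductances with arbitrary tails. It also shows that the conditions $\mathbb E\mu_e<\infty$, $\mathbb E\mu_e^{-1}<\infty$ give a nondegenerate Brownian limit in every dimension. The main step is a maximal inequality for reversible Markov chains, which also yields the Kipnis–Varadhan theorem for almost every starting point.

**1. Introduction.** Let $d\ge1$, and let $\mu_{xy}=\mu_{yx}\in[0,\infty)$, $x,y\in\mathbb Z^d$, be random conductances on a probability space $(\Omega,\mathbb P)$, with $\mu_{xx}=0$. We always suppose that they are stationary and ergodic under translations, and that $\mu_x=\sum_y\mu_{xy}<\infty$. Write $E_d$ for the set of nearest neighbour bonds. Long bonds are allowed, and we call the model *nearest neighbour* if $\mu$ vanishes off $E_d$.

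We also suppose that the graph formed by the bonds with $\mu_{xy}>0$ has a.s. exactly one infinite component $\mathcal C$, and we set $\mathbb P_0=\mathbb P(\cdot\,|\,0\in\mathcal C)$. If $\mu_e>0$ for all $e\in E_d$, this is automatic and $\mathbb P_0=\mathbb P$.

The variable speed random walk (VSRW) and the constant speed random walk (CSRW) of this random conductance model (RCM) have generators

$$\mathcal L_Vf(x)=\sum_y\mu_{xy}(f(y)-f(x)),\qquad \mathcal L_Cf(x)=\mu_x^{-1}\mathcal L_Vf(x).\tag{1.1}$$

We denote the VSRW by $X$, and its law in the environment $\omega$, started at $x$, by $P^x_\omega$. Put $X^{(\varepsilon)}_t=\varepsilon X_{t/\varepsilon^2}$. The quenched functional central limit theorem (QFCLT) is the assertion that, for $\mathbb P_0$-a.a. $\omega$, the $P^0_\omega$-law of $X^{(\varepsilon)}$ converges in the Skorokhod topology to that of a Brownian motion. The averaged version has long been known when $\mathbb E\sum_x\mu_{0x}|x|^2<\infty$ (see [14, 20]). Earlier quenched results fall into three groups.

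*Case 1. I.i.d. nearest neighbour conductances.* Percolation clusters were treated in [8, 25, 26], and bounded conductances in [12, 24]. Barlow and Deuschel [6] proved the QFCLT for $\mu_e\in[1,\infty)$ with no moment condition. The general case $\mathbb P(\mu_e>0)>p_c(d)$ is in [2].

*Case 2. Ergodic nearest neighbour conductances with $\mathbb E\mu_e^p+\mathbb E\mu_e^{-q}<\infty$.* Biskup [10] showed that $p=q=1$ suffices when $d\le2$. In higher dimensions the QFCLT was proved for $1/p+1/q<2/d$ in [3] (see [16] for random subgraphs), and for $1/p+1/q<2/(d-1)$ by Bella and Schäffner [7]. It has been conjectured that $p=q=1$ suffices for all $d$; see [3, 11] and the survey [1].

*Case 3. Long-range conductances.* Biskup, Chen, Kumagai and Wang [11] proved the QFCLT when $\sum_x\mu_{0x}|x|^2\in L^p$ and $\mu_e^{-1}\in L^q$ for $e\in E_d$, with $1/p+1/q<2/d$. For long-range percolation with connection probabilities $|x|^{-s+o(1)}$ this requires $s>2d$. They left the range $d+2<s\le 2d$ as an open problem.

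We treat all three cases under the single hypothesis

$$\mathbb E_0E^0_\omega\sup_{0\le t\le1}|X_t|^2<\infty.\tag{1.2}$$

The supremum is taken to be infinite if $X$ explodes by time 1. Thus, by the Markov property, (1.2) implies that $X$ is conservative on $\mathcal C$.

THEOREM 1.1. *Assume (1.2).*

(a) *There is a nonrandom matrix $\Sigma_V$ such that, for $\mathbb P_0$-a.a. $\omega$, the $P^0_\omega$-law of $X^{(\varepsilon)}$ converges to that of a Brownian motion with covariance $\Sigma_V$. Moreover $t^{-1}E^0_\omega X_tX_t^T\to\Sigma_V$, $\mathbb P_0$-a.s.*

(b) *The QFCLT holds for the CSRW, and for its discrete time jump chain, with covariance $\Sigma_V/\mathbb E_0\mu_0$. This is read as $0$ if $\mathbb E_0\mu_0=\infty$.*

(c) *$\Sigma_V$ is positive definite under either of the following conditions:*

  (i) *$\mathbb E\mu_e^{-1}<\infty$ for all $e\in E_d$;*

  (ii) *$d\ge2$ and, for some $\delta>0$, the set $\{e\in E_d:\mu_e\ge\delta\}$ stochastically dominates a supercritical Bernoulli bond percolation.*

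Condition (1.2) concerns only a bounded time interval, and can be checked without heat kernel bounds.

THEOREM 1.2. *Each of the following implies (1.2).*

(a) *$\mathbb E\sum_x\mu_{0x}|x|^2<\infty$.*

(b) *The model is nearest neighbour and, for some $K<\infty$, the cluster of $0$ in $\{e:\mu_e>K\}$ has a square integrable diameter.*

(c) *The model is nearest neighbour and has a finite range of dependence.*

COROLLARY 1.3. *The VSRW satisfies the QFCLT, with $\Sigma_V$ positive definite, in each of the following cases.*

(a) *$\mathbb E\sum_x\mu_{0x}|x|^2<\infty$, and $\mathbb E\mu_e^{-1}<\infty$ for $e\in E_d$.*

(b) *$d\ge2$, the model is nearest neighbour with a finite range of dependence, and $\mu_e>0$ a.s. for $e\in E_d$.*

(c) *$d\ge2$, the model is nearest neighbour and i.i.d., and $\mathbb P(\mu_e>0)>p_c(d)$.*

Part (a) proves the conjecture in Case 2. It also settles the problem in Case 3, since it applies to long-range percolation with any $s>d+2$ when the nearest neighbour bonds are present. Part (b) contains Theorem 1.1 of [6]; note that $\Sigma_V$ is a multiple of the identity when $\mathbb P$ is invariant under the lattice symmetries. Part (c) is the theorem of [2], of which we obtain a new proof. Theorems 1.1(a) and 1.2(a) need no lower bound on the conductances. Such bounds are used only to show that the limit is nondegenerate.

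Our main estimate makes no use of the lattice, and it has the following further consequence.

THEOREM 1.4. *Let $Z$ be a Markov chain on a standard Borel space, whose kernel $Q$ is reversible and ergodic for a probability measure $\pi$. Let $V\in L^2(\pi)$, let $\rho_V$ be its spectral measure for $I-Q$, and suppose that $\int s^{-1}\rho_V(ds)<\infty$. Then for $\pi$-a.e. $z$, when the chain starts at $z$, the process $n^{-1/2}\sum_{k<\lfloor nt\rfloor}V(Z_k)$ converges in law to a Brownian motion with variance $\int(2-s)s^{-1}\rho_V(ds)$.*

Kipnis and Varadhan proved this for the chain with initial law $\pi$, and asked in Remark 1.7 of [20] whether it holds from almost every point. The closest earlier result we know is that of Cuny and Peligrad [13], building on [15]. They obtain the quenched CLT when an extra factor $(\log^+|\log s|)^2$ is inserted in the integrability condition.

REMARK 1.5. Some hypothesis such as (1.2) is needed. For $d=2$ and any $p<1$, there is in [5] an ergodic environment with $\mathbb E(\mu_e^p\vee\mu_e^{-p})<\infty$ for which the QFCLT fails. So the first moment in Theorem 1.2(a) cannot be replaced by a lower one. We do not extend the Gaussian bounds or the local limit theorem of [6]. These can fail even for bounded i.i.d. conductances (see [9]).

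Most proofs of the QFCLT show that the corrector is sublinear uniformly on large balls. By [11] this can be false when $1/p+1/q>2/(d-1)$. It is proposed there to control the corrector only along the path, as was done for periodic diffusions in [4], and this is what we do.

We bound the quenched second moment of any antisymmetric additive functional of a reversible chain by the $L^2$ norm of one increment (Theorem 3.1). To do so we use the resolvent approximations $v_n$ to the corrector, for which $\sum_n v_n^2/n$, taken over dyadic $n$, is integrable. We observe the chain only on a set $G$ where this sum is bounded. On $G$, the main error in the energy estimate for $v_n$ is itself the drift of an antisymmetric functional. A spectral bound then shows that these errors are square summable over dyadic $n$, and so tend to zero almost everywhere.

Several ingredients come from earlier work. The resolvent and spectral estimates are of the kind used in [13, 15, 20]. The forward–backward martingale decomposition is due to Lyons and Zheng [23]. The walk is observed on a good set in [2, 12, 24], where that set is a percolation cluster. The use of the time 1 skeleton to deal with $\mathbb E\mu_e=\infty$ is taken from [6].

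Sections 2 and 3 concern a general reversible chain, and end with the proof of Theorem 1.4. Theorem 1.2 is proved in Section 4, and Theorem 1.1(a), (b) in Section 5. Section 6 proves Theorem 1.1(c) and Corollary 1.3.

**2. Spectral and excursion bounds for a reversible chain.** Let $(\mathcal S,\pi)$ be a standard Borel probability space, and $(Z_n,n\ge0)$ a Markov chain on $\mathcal S$ with kernel $Q$. Write $P^z$ for its law started at $z$, and $P^\pi=\int P^z\pi(dz)$. The following is in force in this section and the next.

ASSUMPTION 2.1. (1) The measure $\pi(dz)Q(z,dz')$ is symmetric.

(2) If $Q1_A=1_A$ $\pi$-a.e., then $\pi(A)\in\{0,1\}$.

Under $P^\pi$ the chain is then stationary and ergodic, and $(Z_0,\dots,Z_n)$ has the same law as $(Z_n,\dots,Z_0)$. For a.e. $z$ the chain $P^z$-a.s. avoids any given $\pi$-null set, so identities which hold a.e. may be used along the path.

We use the ergodic theorems of Birkhoff and of Hopf and Dunford–Schwartz (see [21], Chapter 1). They state that if $f\in L^1(\pi)$ then, for a.e. $z$,

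$$\frac1n\sum_{k<n}f(Z_k)\to\pi(f),\qquad P^z\text{-a.s.},\tag{2.1}$$

$$\frac1n\sum_{k<n}Q^kf(z)\to\pi(f).\tag{2.2}$$

LEMMA 2.2. *Let $W_k\ge0$, $k\ge 0$, be r.v., possibly defined on an extension of the path space. Suppose that under $P^z$ the conditional law of $W_k$ given $Z_k=y$ is the $P^y$-law of $W_0$. If $E^\pi W_0^2<\infty$, then $n^{-1}E^z\max_{k<n}W_k^2\to0$ for a.e. $z$.*

PROOF. Let $f_K(z)=E^z(W_0^2;W_0>K)$. Then

$$E^z\max_{k<n}W_k^2\le K^2+\sum_{k<n}Q^kf_K(z).$$

Apply (2.2), and let $K\to\infty$ through the integers. □

Let $\mathbb D=\{2,4,8,\dots\}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the inner product and norm of $L^2(\pi)$.

LEMMA 2.3. *Let $(Y,Y')$ have law $\pi(dz)Q(z,dz')$. Let $\gamma$ be a square integrable r.v. such that $(Y,Y',\gamma)$ and $(Y',Y,-\gamma)$ have the same law. Define $b$ by $b(Y)=E(\gamma|Y)$, and let $\rho$ be the spectral measure of $b$ for $I-Q$. Then*

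$$\int_{[0,2]}s^{-1}\rho(ds)\le\tfrac12E\gamma^2,\tag{2.3}$$

$$\Big\|\sum_{k<n}Q^kb\Big\|_2^2\le nE\gamma^2,\qquad n\ge1,\tag{2.4}$$

$$\sum_{n\in\mathbb D}\frac1n\Big\|\sum_{k\ge0}(1-1/n)^kQ^kb\Big\|_2^2\le8E\gamma^2.\tag{2.5}$$

PROOF. For $f\in L^2(\pi)$ the symmetry gives $\langle b,f\rangle=\frac12E[\gamma(f(Y)-f(Y'))]$. Hence

$$\langle b,f\rangle^2\le\tfrac12E\gamma^2\,\langle f,(I-Q)f\rangle.$$

Take $f=(\lambda+I-Q)^{-1}b$ with $\lambda>0$. Then

$$\langle f,(I-Q)f\rangle\le\langle b,f\rangle=\int(\lambda+s)^{-1}\rho(ds),$$

and letting $\lambda\downarrow0$ gives (2.3).

For $s\in(0,2]$ we have $|\sum_{k<n}(1-s)^k|\le n\wedge(2/s)$. The square of this sum is therefore at most $2n/s$, and (2.4) follows.

If $n\ge2$ then $1-(1-1/n)(1-s)\ge(1+ns)/(2n)$. So the left side of (2.5) is at most

$$\int\sum_{n\in\mathbb D}\frac{4n}{(1+ns)^2}\,\rho(ds)\le\int\frac4s\sum_{n\in\mathbb D}\Big(ns\wedge\frac1{ns}\Big)\rho(ds)\le16\int s^{-1}\rho(ds).\qquad\square$$

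Let $G\subset\mathcal S$ with $\pi(G)>0$. Write $\pi_G=\pi(\cdot\,|G)$, and $P^G$ for the law of $Z$ with initial distribution $\pi_G$. Set

$$\tau_0=0,\qquad\tau_i=\min\{k>\tau_{i-1}:Z_k\in G\},\qquad\tau=\tau_1,\qquad Y_i=Z_{\tau_i}.$$

By (2.1) these times are finite, $P^\pi$-a.s. Let $R$ be the kernel of the Markov chain $Y$ on $G$. The next lemma is classical; part (b) is Kac's formula.

LEMMA 2.4. (a) *Under $P^G$ the paths $(Z_0,\dots,Z_\tau)$ and $(Z_\tau,\dots,Z_0)$ have the same law.*

(b) *For $f\ge0$, $E^G\sum_{k<\tau}f(Z_k)=\pi(f)/\pi(G)$.*

(c) *The pair $(R,\pi_G)$ satisfies Assumption 2.1.*

PROOF. (a) For each $k$, the event $\{Z_0\in G,\tau=k\}$ is preserved by reversal of $(Z_0,\dots,Z_k)$.

(b) Reversing each term, we have

$$\sum_{k\ge0}E^\pi(f(Z_k);Z_0\in G,\tau>k)=\sum_{k\ge0}E^\pi(f(Z_0);Z_0,\dots,Z_{k-1}\notin G,Z_k\in G)=\pi(f).$$

(c) Symmetry follows from (a). Suppose $A\subset G$, $\pi(A)>0$ and $R1_A=1_A$ a.e. on $G$. Started from a.e. point of $A$, the chain $Z$ never visits $G\setminus A$. So $\pi(G\setminus A)=0$ by (2.1). □

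Let $\mathcal H$ be the Hilbert space of functions $g:\mathcal S^2\to\mathbb R$ such that

$$g(z,z')=-g(z',z),\qquad\|g\|^2=E^\pi g(Z_0,Z_1)^2<\infty.$$

For $g\in\mathcal H$ put

$$S_n=S_n(g)=\sum_{k<n}g(Z_k,Z_{k+1}),\qquad b(z)=b_g(z)=E^zg(Z_0,Z_1).$$

LEMMA 2.5. *Let $g\in\mathcal H$ and $D=\max_{k\le\tau}|S_k|$. Then*

$$E^GD^2\le16\|g\|^2/\pi(G),\tag{2.6}$$

$$E^\pi S_n^2\le4n\|g\|^2,\qquad n\ge1.\tag{2.7}$$

PROOF. Let $\kappa^2=\|g\|^2/\pi(G)$ and $w(z)=E^zg(Z_0,Z_1)^2$. The process

$$m_k=S_k-\sum_{j<k}b(Z_j)\tag{2.8}$$

is a martingale. By Doob's inequality and Lemma 2.4(b),

$$E^G\max_{k\le\tau}m_k^2\le4E^G\sum_{k<\tau}w(Z_k)=4\kappa^2.$$

Let $m^*$ be given by (2.8) for the reversed path $(Z_\tau,\dots,Z_0)$. By Lemma 2.4(a) it satisfies the same bound. Since $g$ is antisymmetric,

$$m^*_\tau-m^*_{\tau-k}=-S_k-\sum_{j=1}^kb(Z_j).$$

Therefore

$$2S_k=m_k-(m^*_\tau-m^*_{\tau-k})+b(Z_0)-b(Z_k),\qquad0\le k\le\tau.\tag{2.9}$$

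As $b^2\le w$, Lemma 2.4(b) shows that $\max_{0\le k<\tau}|b(Z_k)|$ has norm at most $\kappa$ in $L^2(P^G)$. By reversal, so does $\max_{1\le k\le\tau}|b(Z_k)|$. Thus (2.9) gives

$$2(E^GD^2)^{1/2}\le2\kappa+4\kappa+2\kappa,$$

which is (2.6).

For (2.7), use (2.9) under $P^\pi$, with both $\tau$ and $k$ replaced by $n$. This gives $(E^\pi S_n^2)^{1/2}\le(\sqrt n+1)\|g\|$. □

**3. Maximal inequality and martingale approximation.** The following bound is the main step of the paper.

THEOREM 3.1. *Let $g\in\mathcal H$. For $\pi$-a.e. $z$,*

$$\limsup_{n\to\infty}\frac1nE^z\max_{k\le n}S_k(g)^2\le128\|g\|^2.\tag{3.1}$$

We first choose the set $G$. For $n\in\mathbb D$ let $\theta=\theta_n=1-1/n$, and

$$v_n(z)=\sum_{k\ge0}\theta^kQ^kb(z)=E^z\sum_{k\ge0}\theta^k(S_{k+1}-S_k).\tag{3.2}$$

For a.e. $z$ the last series converges absolutely in $L^1(P^z)$. By (2.5), $\sum_{n\in\mathbb D}v_n^2/n<\infty$ a.e. In particular $v_n/\sqrt n\to0$ a.e. along $\mathbb D$.

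Fix $\alpha\in(0,1)$. By Egorov's theorem there exist $K<\infty$ and a set $G$, with $\pi(G)\ge\alpha$, such that

$$\sum_{n\in\mathbb D}\frac{v_n(z)^2}n\le K\qquad\text{for }z\in G,\tag{3.3}$$

$$\delta_n:=n^{-1/2}\sup_G|v_n|\to0\qquad\text{as }n\to\infty\text{ in }\mathbb D.\tag{3.4}$$

We use the notation of Section 2 for this set, and start the chain in $G$. Let $\mathcal G_i$ be the $\sigma$-field of events up to time $\tau_i$. For $i\ge1$ set

$$\ell_i=\tau_i-\tau_{i-1},\qquad\xi_i=S_{\tau_i}-S_{\tau_{i-1}},\qquad D_i=\max_{\tau_{i-1}\le k\le\tau_i}|S_k-S_{\tau_{i-1}}|.$$

For $n\in\mathbb D$ define

$$\eta_{n,i}=\xi_i+v_n(Y_i)-v_n(Y_{i-1}),\qquad r_n(z)=E^z\eta_{n,1},$$

$$U_{n,i}=(2D_i+\delta_n\sqrt n)\Big(1\wedge\frac{\ell_i}n\Big).$$

Finally let $H(z)=E^z(D_1^2+2\tau)$. By Lemmas 2.4(b) and 2.5, $H\in L^1(\pi_G)$.

LEMMA 3.2. *For a.e. $z\in G$ we have $|r_n(z)|\le E^zU_{n,1}$. If $\delta_n\le1$, then also*

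$$|v_n(z)r_n(z)|\le\delta_nH(z).\tag{3.5}$$

PROOF. Applying the strong Markov property at $\tau$ in (3.2),

$$v_n(z)=E^z\Big(\sum_{k<\tau}\theta^k(S_{k+1}-S_k)+\theta^\tau v_n(Y_1)\Big).$$

Hence

$$r_n(z)=E^z\Big(\sum_{k<\tau}(1-\theta^k)(S_{k+1}-S_k)+(1-\theta^\tau)v_n(Y_1)\Big).$$

By summation by parts, the sum in this display equals

$$\sum_{j=1}^{\tau-1}(\theta^{j-1}-\theta^j)(S_\tau-S_j).$$

Its modulus is thus at most $2D_1(1-\theta^\tau)$. Since $Y_1\in G$ and $1-\theta^\tau\le1\wedge(\tau/n)$, the first assertion follows.

Now $1\wedge(\tau/n)$ is bounded by both $(\tau/n)^{1/2}$ and $\tau/n$. So

$$|v_n(z)r_n(z)|\le\delta_n\sqrt n\,E^zU_{n,1}\le\delta_nE^z(2D_1\sqrt\tau+\delta_n\tau)\le\delta_nH(z).\qquad\square$$

LEMMA 3.3. *For a.e. $z\in G$,*

$$\limsup_{n\to\infty,\ n\in\mathbb D}\ \frac1n\sum_{i=1}^nE^z\eta_{n,i}^2\le E^G\xi_1^2.\tag{3.6}$$

PROOF. If $\xi,a,a'$ are real numbers and $\eta=\xi+a'-a$, then

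$$\eta^2+(a'-a)^2=\xi^2+2(a+a')\xi+2(a'^2-a^2)-4a\eta.$$

Use this with $\xi=\xi_1$, $a=v_n(Y_0)$ and $a'=v_n(Y_1)$. Write

$$\gamma_n=(v_n(Y_0)+v_n(Y_1))\xi_1,\qquad c_n(z)=E^z\gamma_n,\qquad f(z)=E^z\xi_1^2.$$

Taking expectations, we obtain for a.e. $z\in G$

$$E^z\eta_{n,1}^2\le f(z)+2c_n(z)+2\big(R(v_n^2)(z)-v_n(z)^2\big)-4v_n(z)r_n(z).\tag{3.7}$$

Apply the positive operator $\bar R_n=n^{-1}\sum_{i<n}R^i$ to (3.7). The third term on the right telescopes. So, by (3.4) and (3.5), for all large $n\in\mathbb D$,

$$\frac1n\sum_{i=1}^nE^z\eta_{n,i}^2\le\bar R_nf(z)+2\bar R_nc_n(z)+2\delta_n^2+4\delta_n\bar R_nH(z).\tag{3.8}$$

By (2.2) for the chain $Y$, the first term on the right tends a.e. to $E^G\xi_1^2$, and the last tends a.e. to $0$.

It remains to treat $\bar R_nc_n$. Reversing the first excursion exchanges $Y_0$ and $Y_1$ and changes the sign of $\xi_1$. So by Lemma 2.4(a), $(Y_0,Y_1,\gamma_n)$ and $(Y_1,Y_0,-\gamma_n)$ have the same law under $P^G$. We may therefore use (2.4) for the pair $(R,\pi_G)$. Together with (3.3) this gives

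$$\begin{aligned}\sum_{n\in\mathbb D}\|\bar R_nc_n\|^2_{L^2(\pi_G)}&\le\sum_{n\in\mathbb D}\frac{E^G\gamma_n^2}n\\&\le2E^G\Big(\xi_1^2\sum_{n\in\mathbb D}\frac{v_n(Y_0)^2+v_n(Y_1)^2}n\Big)\le4KE^G\xi_1^2.\end{aligned}$$

This is finite by (2.6). Hence $\bar R_nc_n\to0$ a.e. on $G$ along $\mathbb D$, and (3.6) follows from (3.8). □

PROOF OF THEOREM 3.1. Let $z\in G$ lie outside a suitable null set, and let $n\in\mathbb D$. Under $P^z$,

$$L_j=\sum_{i=1}^j(\eta_{n,i}-r_n(Y_{i-1}))$$

is a square integrable $(\mathcal G_j)$-martingale, and

$$S_{\tau_j}=L_j+\sum_{i=1}^jr_n(Y_{i-1})+v_n(Y_0)-v_n(Y_j).\tag{3.9}$$

Let $N=\min\{i:\tau_i\ge n\}$. Then $N\le n$ and $\{i\le N\}\in\mathcal G_{i-1}$. Put

$$A_j=\sum_{i=1}^jE^z(U_{n,i}1_{\{i\le N\}}|\mathcal G_{i-1}),\qquad B=\sum_{i=1}^NU_{n,i},\qquad D_n^*=\max_{i\le n}D_i.$$

Each $k\le n$ lies in $[\tau_j,\tau_{j+1}]$ for some $j<N$. So by (3.9), Lemma 3.2 and the strong Markov property,

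$$\max_{k\le n}|S_k|\le\max_{j\le n}|L_j|+A_n+2\delta_n\sqrt n+D_n^*.\tag{3.10}$$

We claim that the last three terms are $o(\sqrt n)$ in $L^2(P^z)$, as $n\to\infty$ in $\mathbb D$. For $\delta_n\sqrt n$ this is (3.4). For $D_n^*$ it follows from (2.6) and Lemma 2.2, applied to the chain $Y$ with $W_i=D_{i+1}$.

For $A_n$ we use a standard bound for compensators (see [17]). Since $A$ is increasing and $A_i$ is $\mathcal G_{i-1}$-measurable,

$$E^zA_n^2\le2\sum_{i=1}^nE^z\big(A_i(A_i-A_{i-1})\big)=2\sum_{i=1}^nE^z\big(A_iU_{n,i}1_{\{i\le N\}}\big)\le2E^z(A_nB).$$

All these terms are finite, so $E^zA_n^2\le4E^zB^2$. As $\tau_{N-1}<n$, we have $\sum_{i\le N}(1\wedge(\ell_i/n))\le2$. Thus $B\le4D_n^*+2\delta_n\sqrt n$, and the claim follows.

By Doob's inequality, $E^z\max_{j\le n}L_j^2\le4\sum_{i\le n}E^z\eta_{n,i}^2$. So (3.10), Lemma 3.3 and (2.6) give, for a.e. $z\in G$,

$$\limsup_{n\to\infty,\ n\in\mathbb D}\frac1nE^z\max_{k\le n}S_k^2\le4E^G\xi_1^2\le64\|g\|^2/\alpha.$$

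Every interval $[n,2n]$ meets $\mathbb D$, so the upper limit over all $n$ is at most $128\|g\|^2/\alpha$. This holds on a set of measure at least $\alpha$, and letting $\alpha\uparrow1$ proves (3.1). □

We now use the usual decomposition into potential and solenoidal parts (compare [6, 25]). For bounded $F:\mathcal S\to\mathbb R$ let $\nabla F(z,z')=F(z')-F(z)$, and let $\mathcal H_p$ be the closure in $\mathcal H$ of these gradients. By antisymmetry,

$$(g,\nabla F)_{\mathcal H}=-2\langle b_g,F\rangle.\tag{3.11}$$

THEOREM 3.4. *Let $g\in\mathcal H$, and write $g=h+\chi$ with $\chi\in\mathcal H_p$ and $h\perp\mathcal H_p$. For a.e. $z$ the process $M_n=S_n(h)$ is a square integrable $P^z$-martingale, and*

$$\lim_{n\to\infty}\frac1nE^z\max_{k\le n}|S_k(g)-M_k|^2=0.\tag{3.12}$$

*Also $n^{-1}E^\pi|S_n(g)-M_n|^2\to0$.*

PROOF. By (3.11) we have $b_h=0$ a.e., which gives the martingale property. Choose bounded $F_j$ with $\|\chi-\nabla F_j\|\to0$. Then

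$$S_k(g)-M_k=S_k(\chi-\nabla F_j)+F_j(Z_k)-F_j(Z_0).$$

By Theorem 3.1, for a.e. $z$ the upper limit of the expression in (3.12) is at most $128\|\chi-\nabla F_j\|^2$ for every $j$. This proves (3.12). The last assertion follows in the same way from (2.7). □

The limit theorem for the martingale part is well known.

LEMMA 3.5. *Let $h:\mathcal S^2\to\mathbb R^d$ satisfy $E^\pi|h(Z_0,Z_1)|^2<\infty$, and $E^zh(Z_0,Z_1)=0$ for a.e. $z$. Set*

$$M_n=\sum_{k<n}h(Z_k,Z_{k+1}),\qquad\Sigma=E^\pi M_1M_1^T.$$

*Then for a.e. $z$ the $P^z$-law of $n^{-1/2}M_{\lfloor nt\rfloor}$ converges to that of a Brownian motion with covariance $\Sigma$, and $n^{-1}E^zM_nM_n^T\to\Sigma$.*

PROOF. Let $C(z)=E^zM_1M_1^T$ and $f_K(z)=E^z(|M_1|^2;|M_1|>K)$. By (2.1), for a.e. $z$ the conditional covariances $n^{-1}\sum_{k<\lfloor nt\rfloor}C(Z_k)$ converge $P^z$-a.s. to $t\Sigma$. For $u>0$, the Lindeberg sums $n^{-1}\sum_{k<\lfloor nt\rfloor}f_{u\sqrt n}(Z_k)$ have upper limit at most $t\pi(f_K)$ for every $K$, so they tend to $0$. These are the two hypotheses of the martingale FCLT ([19], Theorem VIII.3.33). The last statement is (2.2) for the entries of $C$. □

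PROOF OF THEOREM 1.4. Let $J=\int s^{-1}\rho_V(ds)$. For bounded $F$, the spectral theorem and Cauchy–Schwarz give

$$4\langle V,F\rangle^2\le4J\langle F,(I-Q)F\rangle=2J\|\nabla F\|^2.$$

By the Riesz representation theorem and (3.11), there exists $g\in\mathcal H_p$ with $b_g=V$ and $\|g\|^2\le2J$. By (2.3), in fact $\|g\|^2=2J$.

With $m$ as in (2.8), we have $\sum_{k<n}V(Z_k)=S_n(g)-m_n$. Since $g\in\mathcal H_p$, (3.12) holds with $M=0$, so $S(g)$ is negligible. Now apply Lemma 3.5 to $-m$. Its increments have variance

$$\|g\|^2-\|V\|_2^2=\int(2-s)s^{-1}\rho_V(ds).\qquad\square$$

**4. Displacement bounds for the RCM.** We return to the lattice and prove Theorem 1.2. Take $\Omega$ to be the canonical space, with shifts $T_x$ satisfying $\mu_{yz}(T_x\omega)=\mu_{x+y,x+z}(\omega)$. Let $\mathbb P^*=\mathbb P\times P^0_\omega$, let $\zeta$ be the explosion time of $X$, and set $q^\omega_t(x,y)=P^x_\omega(X_t=y,t<\zeta)$. This kernel is symmetric in $x$ and $y$. Hence, by stationarity, for any $f\ge0$ on $\Omega^2$,

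$$\mathbb E\sum_xq_t^\omega(0,x)f(\omega,T_x\omega)=\mathbb E\sum_xq_t^\omega(0,x)f(T_x\omega,\omega).\tag{4.1}$$

A *stationary partition* is a measurable random partition of $\mathbb Z^d$ into finite cells, such that the cell $\Gamma_x$ containing $x$ satisfies $\Gamma_x(\omega)=x+\Gamma_0(T_x\omega)$. Write $\Delta_x$ for the Euclidean diameter of $\Gamma_x$. The next criterion places no restriction on the conductances inside a cell.

PROPOSITION 4.1. *Suppose there is a stationary partition with*

$$\mathbb E\Delta_0^2+\mathbb E\sum_{y\notin\Gamma_0}\mu_{0y}(|y|^2+\Delta_0^2)<\infty.\tag{4.2}$$

*Then $\mathbb E^*\sup_{t\le1}|X_t|^2<\infty$, and so (1.2) holds.*

PROOF. By (4.1), $\mathbb E^*(F(T_{X_t}\omega);t<\zeta)\le\mathbb EF$ for $F\ge0$. The compensation formula for the jumps of $X$ therefore gives, for $f\ge0$ on $\Omega\times\mathbb Z^d$,

$$\mathbb E^*\sum_sf(T_{X_{s-}}\omega,X_s-X_{s-})\le\mathbb E\sum_y\mu_{0y}f(\omega,y).\tag{4.3}$$

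Here the first sum is over jump times $s\le1$ with $s<\zeta$.

Take $f=1_{\{y\notin\Gamma_0\}}$. By (4.2) the walk visits finitely many cells, and so finitely many sites, before time $1\wedge\zeta$. It cannot explode within a finite set, so $\zeta>1$ a.s. Thus $X$ is conservative.

Next take $f=\Delta_y^21_{\{y\notin\Gamma_0\}}$. By stationarity and the symmetry of $\mu$,

$$\mathbb E\sum_{y\notin\Gamma_0}\mu_{0y}\Delta_y^2=\mathbb E\sum_{y\notin\Gamma_0}\mu_{0y}\Delta_0^2.$$

So (4.3) yields

$$\mathbb E^*\sup_{t\le1}\Delta_{X_t}^2\le\mathbb E\Delta_0^2+\mathbb E\sum_{y\notin\Gamma_0}\mu_{0y}\Delta_0^2<\infty.\tag{4.4}$$

Let $\psi(x)$ be the barycentre of $\Gamma_x$. Then $|\psi(x)-x|\le\Delta_x$, and

$$|\psi(y)-\psi(0)|\le(|y|+\Delta_0+\Delta_y)1_{\{y\notin\Gamma_0\}}.$$

It follows that $\mathbb E\sum_y\mu_{0y}|\psi(y)-\psi(0)|^j<\infty$ for $j=1,2$. Set

$$\beta(\omega)=\sum_y\mu_{0y}(\psi(y)-\psi(0)),\qquad\Psi_t=\psi(X_t)-\psi(0).$$

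Then $m_t=\Psi_t-\int_0^t\beta(T_{X_s}\omega)\,ds$ is a square integrable $\mathbb P^*$-martingale.

By stationarity and the symmetry of $q_t^\omega$, the time reversal

$$\big(\omega,(X_t)_{t\le1}\big)\mapsto\big(T_{X_1}\omega,(X_{(1-t)-}-X_1)_{t\le1}\big)$$

preserves $\mathbb P^*$; here $X_{0-}=0$. Let $m^*$ be the composition of $m$ with this map. If $t\in[0,1]$ is not a jump time of $X$, then

$$m_1^*-m^*_{1-t}=-\Psi_t-\int_0^t\beta(T_{X_s}\omega)\,ds,$$

and so $2\Psi_t=m_t-(m_1^*-m^*_{1-t})$. By Doob's inequality for $m$ and $m^*$, we have $\sup_{t\le1}|\Psi_t|\in L^2(\mathbb P^*)$. Since $|X_t|\le|\Psi_t|+\Delta_0+\Delta_{X_t}$, the result follows from (4.4). □

PROOF OF THEOREM 1.2. For (a), take the cells to be single points.

For (b), take them to be the clusters of $\{e:\mu_e>K\}$, isolated sites included. Then $\sum_{y\notin\Gamma_0}\mu_{0y}\le2dK$, and (4.2) holds.

For (c), let $p_K=\max_e\mathbb P(\mu_e>K)$. There is $c>0$, depending only on $d$ and the range of dependence, such that every self-avoiding path of $n$ bonds contains at least $cn$ bonds with independent conductances. So, for the cells in (b),

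$$\mathbb P(\Delta_0\ge n)\le(2d)^np_K^{cn}.$$

As $p_K\to0$, condition (b) holds for large $K$. □

**5. Invariance principle.** From now on we assume (1.2). It is convenient that the position of the walk be determined by the environment it sees. We therefore enlarge $\omega$ by attaching to the sites i.i.d. uniform labels, independent of $\mu$. The enlarged system is ergodic, being the product of an ergodic and a mixing system, and the labels do not affect the walk. After removing an invariant null set, $x\mapsto T_x\omega$ is injective for every $\omega$.

As in [6], we sample the walk at integer times. Set

$$\mathcal S=\{\omega:0\in\mathcal C\},\qquad\pi=\mathbb P_0,\qquad Z_n=T_{X_n}\omega.$$

Under $P^0_\omega$ this is a Markov chain started at $\omega$, with kernel

$$QF(\omega)=\sum_xq_1^\omega(0,x)F(T_x\omega).$$

LEMMA 5.1. *The pair $(Q,\pi)$ satisfies Assumption 2.1. Further, for each real $t\ge0$, the law of $T_{X_t}\omega$ under $\mathbb P_0\times P^0_\omega$ is $\mathbb P_0$.*

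PROOF. If $0\in\mathcal C$ and $t>0$, then $q_t^\omega(0,x)>0$ exactly when $x\in\mathcal C$. Symmetry and the last assertion thus follow from (4.1), applied to functions supported on $\mathcal S^2$.

Suppose $Q1_A=1_A$ a.e. Then, $\mathbb P$-a.s., $1_A(T_x\omega)$ takes the same value for all $x\in\mathcal C$. Since the infinite component is unique, this value is a translation invariant function of $\omega$, and hence is a.s. constant. So $\mathbb P_0(A)\in\{0,1\}$. □

PROOF OF THEOREM 1.1(a), (b). Define $g:\mathcal S^2\to\mathbb R^d$ by $g(\omega,\omega')=x$ if $\omega'=T_x\omega$, and $g(\omega,\omega')=0$ if there is no such $x$. Then $g$ is antisymmetric, its coordinates lie in $\mathcal H$ by (1.2), and $S_n(g)=X_n$. Apply Theorem 3.4 to each coordinate, and let $M$ be the resulting $\mathbb R^d$-valued martingale.

By (1.2), Lemma 2.2 applies to $W_k=\sup_{s\le1}|X_{k+s}-X_k|$. Combining this with (3.12), we obtain

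$$\lim_{n\to\infty}\frac1nE^0_\omega\sup_{t\le n}|X_t-M_{\lfloor t\rfloor}|^2=0,\qquad\mathbb P_0\text{-a.s.}\tag{5.1}$$

Let $\Sigma_V=\mathbb E_0E^0_\omega M_1M_1^T$. Lemma 3.5 and (5.1) give the convergence of the second moments, and that of $X^{(\varepsilon)}$ along $\varepsilon=n^{-1/2}$. For general $\varepsilon$ take $n=\lfloor\varepsilon^{-2}\rfloor$; this changes the space and time scales by factors tending to 1. This proves (a). We also record that, by the last assertion of Theorem 3.4,

$$a\cdot\Sigma_Va=\lim_{n\to\infty}n^{-1}\mathbb E_0E^0_\omega(a\cdot X_n)^2,\qquad a\in\mathbb R^d.\tag{5.2}$$

For (b), consider the r.v. $\int_k^{k+1}\mu_{X_s}\,ds$, $k\ge0$, under $\mathbb P_0\times P^0_\omega$. Given $Z$ they are independent, and the law of the $k$th is a fixed function of $(Z_k,Z_{k+1})$. They therefore form a stationary ergodic sequence, with mean $\mathbb E_0\mu_0\in(0,\infty]$ by Lemma 5.1. Let $\sigma$ be the inverse of $t\mapsto\int_0^t\mu_{X_s}\,ds$. By Birkhoff's theorem, a.s.,

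$$\sigma(t)/t\to c:=1/\mathbb E_0\mu_0\in[0,\infty).$$

The CSRW is $X_{\sigma(t)}$, and

$$\varepsilon X_{\sigma(t/\varepsilon^2)}=X^{(\varepsilon)}_{\varepsilon^2\sigma(t/\varepsilon^2)}.$$

For $\mathbb P_0$-a.a. $\omega$, the time changes $\varepsilon^2\sigma(t/\varepsilon^2)$ converge to $ct$ locally uniformly, $P^0_\omega$-a.s. Since the limit in (a) has continuous paths, the rescaled CSRW converges to a Brownian motion with covariance $c\Sigma_V$.

The $n$th jump time of the CSRW is a sum of $n$ independent exponential r.v. of mean 1. A further time change of the same kind thus gives the result for the jump chain. □

**6. Nondegeneracy of the limit.** We begin with one half of the usual variational formula for $\Sigma_V$. We include a proof, since $\mathbb E\mu_0$ may be infinite. For $a\in\mathbb R^d$ and $F\in L^2(\mathbb P_0)$, extended by $0$ off $\mathcal S$, let

$$\mathcal E(a,F)=\mathbb E_0\sum_y\mu_{0y}(a\cdot y+F\circ T_y-F)^2\in[0,\infty].$$

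LEMMA 6.1. *We have $a\cdot\Sigma_Va\ge\inf\{\mathcal E(a,F):F\in L^2(\mathbb P_0)\}$.*

PROOF. By (1.2) and Lemma 5.1, $\sup_{s\le n}|X_s|$ is square integrable under $\mathbb P_0\times P^0_\omega$ for each $n$. So $F_s(\omega)=E^0_\omega(a\cdot X_s)$ lies in $L^2(\mathbb P_0)$. By dominated convergence it is a.s. continuous in $s$. For $x\in\mathcal C$ put

$$u_s(x)=E^x_\omega(a\cdot X_s)=a\cdot x+F_s(T_x\omega).$$

Then $u_{n-s}(X_s)$, $0\le s\le n$, is a càdlàg square integrable $P^0_\omega$-martingale with final value $a\cdot X_n$. The second moment of this final value is at least the expected sum of the squared jumps of the martingale. By the compensation formula,

$$E^0_\omega(a\cdot X_n)^2\ge\int_0^nE^0_\omega\sum_y\mu_{X_sy}\big(u_{n-s}(y)-u_{n-s}(X_s)\big)^2\,ds.$$

By Lemma 5.1 the $\mathbb P_0$-expectation of the right side is $\int_0^n\mathcal E(a,F_{n-s})\,ds$. Divide by $n$ and use (5.2). □

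PROOF OF THEOREM 1.1(c). Write $e_1,\dots,e_d$ for the unit vectors.

(i) Here $\mathbb P_0=\mathbb P$. For $y=\pm e_j$, stationarity and Cauchy–Schwarz give

$$a_j^2=\big(\mathbb E(a\cdot y+F\circ T_y-F)\big)^2\le\mathbb E\big(\mu_{0e_j}^{-1}\big)\,\mathbb E\big(\mu_{0y}(a\cdot y+F\circ T_y-F)^2\big).$$

So by Lemma 6.1, $a\cdot\Sigma_Va\ge2\sum_ja_j^2/\mathbb E\mu_{0e_j}^{-1}$.

(ii) We use the classical lower bound for conductivity in terms of disjoint crossings. For $O\subset E_d$, let $O_\infty$ be the set of bonds in infinite clusters of $O$. If $O=\{e\in E_d:\mu_e\ge\delta\}$, then the bonds of $O_\infty$ lie in $\mathcal C$, and so

$$\mathcal E(a,F)\ge\delta\,\mathbb E\sum_{y:\{0,y\}\in O_\infty}(a\cdot y+F\circ T_y-F)^2.\tag{6.1}$$

The right side is continuous in $F\in L^2(\mathbb P)$. It is therefore enough to bound it below by $c|a|^2$ when $|F|\le L$, with $c>0$ independent of $L$ and $F$.

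Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, and define

$$J_n(a,O)=\min_u\sum_{\{x,y\}\in O_\infty,\ x,y\in\Lambda_n}(u(x)-u(y))^2,$$

where the minimum is over $u:\Lambda_n\to\mathbb R$ with $|u(x)-a\cdot x|\le L$ for all $x$. The function $a\cdot x+F(T_x\omega)$ is admissible. So by stationarity the right side of (6.1) is at least $\delta|\Lambda_n|^{-1}\mathbb EJ_n(a,O)$.

Since $J_n$ is increasing in $O$, we have $\mathbb EJ_n(a,O)\ge\mathbf E_pJ_n(a,\cdot)$, where $\mathbf E_p$ denotes expectation for Bernoulli percolation with some parameter $p>p_c(d)$. The function $a\mapsto\mathbf E_pJ_n(a,\cdot)$ is convex, and is invariant under changes of sign of the coordinates. Hence, for each $j$,

$$\mathbf E_pJ_n(a,\cdot)\ge\mathbf E_pJ_n(a_je_j,\cdot).$$

By [18], Theorem 7.68 and Lemma 11.22, there is $c_1=c_1(p,d)>0$ such that, with probability tending to 1, the box $\Lambda_n$ has at least $2c_1n^{d-1}$ bond-disjoint open crossings in direction $j$. Each crossing has at least $2n$ bonds. The expected number of bonds of $\Lambda_n$ which lie in finite clusters of at least $2n$ bonds is $o(n^d)$. So, with probability tending to 1, at least $c_1n^{d-1}$ of the crossings lie in an infinite cluster.

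Along each such crossing, a function which is admissible for $a_je_j$ changes by at least $(2n|a_j|-2L)_+$. By Cauchy–Schwarz, on this event,

$$J_n(a_je_j,\cdot)\ge\frac{\big(c_1n^{d-1}(2n|a_j|-2L)_+\big)^2}{d|\Lambda_n|}.$$

Letting $n\to\infty$, we find that the right side of (6.1) is at least $c_2\delta a_j^2$, where $c_2>0$ depends only on $p$ and $d$. Choose $j$ with $a_j^2\ge|a|^2/d$, and apply Lemma 6.1. □

PROOF OF COROLLARY 1.3. In cases (a) and (b) we have $\mathcal C=\mathbb Z^d$. In case (c) the infinite component exists and is unique ([18], Theorem 8.1). In all three cases Theorem 1.2 gives (1.2), so it remains to check a condition of Theorem 1.1(c).

In case (a), condition (i) is assumed. In case (c), condition (ii) holds for small $\delta$. In case (b) we use the theorem of Liggett, Schonmann and Stacey [22]: given $p<1$ and a range of dependence, any random set of bonds with that range, whose marginals are all close enough to 1, dominates Bernoulli percolation with parameter $p$. Since $\min_e\mathbb P(\mu_e\ge\delta)\to1$ as $\delta\to0$, condition (ii) again holds. □
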